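\documentclass[oneside, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}

\title{Asymptotics of Map Enumeration with Bounded Vertex and Face Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count planar maps in which the degrees of the vertices and of the faces are bounded simultaneously. The number of rooted 4-valent planar maps with $m$ edges and no face of degree larger than $d$ is shown to be asymptotic to $C\mu^m m^{-5/2}$ for every $d\ge5$. The same holds for 3-valent maps when $d\ge 7$, and for maps with vertex degrees at most $d'$ when $1/d+1/d'<1/2$. These thresholds are sharp, and arbitrary positive weights may be attached to the degrees. These models of dually weighted graphs therefore have the exponent of pure gravity and no flattening transition. The proof combines a quadratic identity for cylinder generating functions with a holomorphic flow that crosses the critical point.
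\end{abstract}

\section{Introduction}

A \emph{planar map} is a connected graph, possibly with loops and multiple edges, drawn on the sphere without crossings and considered up to orientation-preserving homeomorphism. It is \emph{rooted} if one of its half-edges, or \emph{darts}, is distinguished. Since the work of Tutte \cite{Tu63}, one natural family of rooted planar maps after another has been found to have about $C\mu^m m^{-5/2}$ members with $m$ edges. The constants $C$ and $\mu$ depend on the family and the exponent does not. This universality is the reason why maps serve as a model of two-dimensional quantum gravity.

In the random matrix approach \cite{BIZ80}, the exponent comes from a \emph{string equation}. For 4-valent maps this is $1=z_0+3rz_0^2$, which expresses the coupling $r$ as a function of a planar generating function $z_0$, with a nondegenerate critical point at $z_0=2$. Ercolani, Lega and Tippings \cite{ELT22} computed generating functions of genus up to 7 in terms of $z_0$, and all of them owe their dominant singularity to this one critical point. Among their motivations are foams and cellular tissues. In such tilings the valence is fixed and each cell also has a bounded number of sides. The one-matrix model cannot impose this second constraint.

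The same limitation affects the combinatorial methods. Vertex degrees alone, or face degrees alone, can be controlled by Tutte's equations or by bijections with trees \cite{BC94,BDG04}, and the exponent $-5/2$ is then known in great generality \cite{CDK19,DNY22}. When both are controlled, these decompositions have to remember an unbounded amount of boundary data.

The doubly constrained problem is known in physics as that of \emph{dually weighted graphs}. Di Francesco and Itzykson \cite{DI93} gave a character expansion for it. Kazakov, Staudacher and Wynter \cite{KSW96a,KSW96b} applied a non-rigorous saddle point method to this expansion and solved a special model of quadrangulations with even, unbounded vertex degrees (see also \cite{KL22}). They concluded that no finite penalty on curvature changes the exponent. The rigorous results known to us concern flat tilings with a bounded number of defects, such as fullerenes, whose number grows polynomially \cite{Th98,ES18}. To our knowledge the exponent was not known for 4-valent maps with faces of degree at most $d$ for any $d\ge5$, nor for triangulations with maximal degree at most $d$ for any $d\ge7$.

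We prove that it is $-5/2$ in all of these cases, whatever positive weights are given to the degrees. We do not solve the models explicitly. We show instead that they satisfy a string equation near the critical point, and that positivity forces the critical point to be nondegenerate.

Section \ref{sec:two} states the theorem and the identity on which it rests. Section \ref{sec:branch} uses this identity to control the generating function up to its radius of convergence. Section \ref{sec:string} gives the string equation and the map counts, and Section \ref{sec:concl} lists what remains open. Proofs of the intermediate results are in the appendices.

\section{The Two Constraints}\label{sec:two}

\subsection{Three families of maps}
Fix positive integers $d,d'$ such that
\begin{equation}\label{hyp}
\delta:=\frac12-\frac1d-\frac1{d'}>0 .
\end{equation}
We consider planar maps whose faces have degree at most $d$, in one of three families:
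\begin{itemize}
\item[(I)] $d'=3$ and all vertices have degree 3;
\item[(II)] $d'=4$ and all vertices have degree 4;
\item[(III)] all vertices have degree at most $d'$.
\end{itemize}
The number of darts is a multiple of $\varpi=6,4,2$ respectively. Give a positive weight to each face degree $1,\dots,d$ and to each allowed vertex degree. The weight of a map is the product of the weights of its faces and vertices. Let $A_m$ be the total weight of the rooted maps with $m$ edges.

\begin{theorem}\label{main}
In each of the three families there are $C,\mu>0$ such that
\[
A_m=C\,\mu^m\,m^{-5/2}\big(1+O(1/m)\big)
\]
as $m\to\infty$ through multiples of $\varpi/2$. The growth rate $\mu$ is a real-analytic function of the weights. Moreover, let $\mathbf N_m$ list the numbers of faces and vertices of each allowed degree in a rooted map with $m$ edges, drawn proportionally to its weight. Then $(\mathbf N_m-m\boldsymbol\nu)/\sqrt m$ converges in law to a centered, possibly degenerate, Gaussian vector, for some $\boldsymbol\nu$ with positive entries.
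\end{theorem}

\begin{rem}
By duality, (I) and (II) count triangulations and quadrangulations of bounded degree. In (I), the weight $e^{-\beta(k-6)^2}$ for degree $k$ gives discrete $R^2$ gravity with a cutoff on curvature. The theorem shows that $\mu$ is analytic in $\beta\in\mathbb R$ and that the exponent does not depend on $\beta$.
\end{rem}

\subsection{Hypermaps and a quadratic identity}
We treat faces, vertices and edges symmetrically. A \emph{hypermap} on $n$ darts is a triple of permutations of $\{1,\dots,n\}$ that has product one and generates a transitive group \cite{LZ04}. The cycles of the $\alpha$th permutation are the \emph{cells} of type $\alpha$, and the hypermap is planar when it has $n+2$ cells. Maps are the hypermaps whose cells of type 3 all have degree 2. Their cells of types 1 and 2 are the faces and the vertices.

An index $a=(\alpha,k)$, also written $\alpha k$, refers to cells of type $\alpha$ and degree $k$, and $N_a$ is their number. Set
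\[
F=\sum_{n\ge1}\frac{q^n}{n!}\sum_{\substack{\text{planar hypermaps}\\ \text{on $n$ darts}}}\ \prod_a x_a^{N_a},\qquad q=e^\tau .
\]
Subscripts $a$ and $\tau$ on $F$ denote derivatives in $x_a$ and $\tau$.

We work with triples $f=(f_1,f_2,f_3)$ of Laurent series in $z$, multiplied componentwise. We write $f'=z\,\partial_zf$ and $\langle f\rangle=\sum_\beta[z^0]f_\beta$. The part of $f$ with positive powers is $f^+$, and $\mathbf 1_\alpha$ is the indicator of the component $\alpha$. Define
\[
h_\beta=\sum_{l\ge1}x_{\beta l}z^{-l}+\sum_{l\ge1}lF_{\beta l}z^l,\qquad
\omega_0=1,\qquad \omega_\tau=\partial_\tau h,\qquad \omega_a=\partial_ah .
\]
Let $\xi_a,\xi_\tau$ be the triples without constant term such that $\xi_a'=\omega_a$ and $\xi_\tau'=\omega_\tau$. Thus $h$ counts discs, while $\omega_a$ and $\xi_a$ count cylinders. Counting darts and cells gives $F_\tau=\sum_kkx_{\alpha k}F_{\alpha k}$ and $2F=\sum_ax_aF_a-F_\tau$. Hence
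\begin{equation}\label{hom}
\omega_\tau-\sum_kkx_{\alpha k}\omega_{\alpha k}=\mathbf 1_\alpha h',\qquad \sum_ax_a\omega_a-\omega_\tau=h .
\end{equation}

\begin{theorem}\label{quad}
For all indices $a,b$ one has $\langle h\,\omega_a\,\xi_b\rangle=0$.
\end{theorem}

\begin{cor}\label{span}
Let $f$ be one of $h\omega_a$, $h'\xi_a$, $\omega_a\omega_b-h'\partial_b\xi_a$, and let $f^0$ be $F_{\tau a}$, $-F_{\tau a}$, $F_{\tau ab}$ respectively. Then
\[
f=f^0\omega_0+\sum_{\beta,l}\big([z^{-l}]f_\beta\big)\,\omega_{\beta l}.
\]
\end{cor}

Both statements are proved in Appendix \ref{app:quad}.

\subsection{Reduction to finitely many unknowns}
Put $(p_1,p_2,p_3)=(d,d',2)$, so that $\delta=1-\sum_\alpha1/p_\alpha$. Put $(e_1,e_2,e_3)=(1,2,2)$ in case (II) and $(1,1,1)$ otherwise. From now on we only use indices $\alpha k$ with $e_\alpha\mid k$, and we set $x_a=0$ outside
\[
B=\{\alpha k:\ e_\alpha\mid k,\ k\le p_\alpha\}.
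\]
This is consistent in case (II), because a hypermap has an even total number of odd cells of types 2 and 3. The component $\alpha$ of each series above is therefore a series in $z^{e_\alpha}$. We drop the subscript on $p$ and $e$ when the type is clear.

The variables are $t=(\tau,(x_a)_{a\in B})$. The weights of Theorem \ref{main} define a point $x^*$, with $x^*_{3,2}=1$ and $x_a^*=0$ for forbidden degrees. We call $a\in B$ \emph{active} if $x_a^*>0$. Let $q_c=e^{\tau_c}$ be the radius of convergence of $F$ at $x^*$, and let $t^*=(\tau_c,x^*)$. The points $(\tau,x^*)$ with $\tau<\tau_c$ form the \emph{ray}.

We have $q_c>0$, since there are at most exponentially many rooted planar hypermaps. We have $q_c<\infty$, since each family is infinite: it contains the fullerenes, their duals, or the iterated medial maps of the tetrahedron. Hypermaps with at most six darts show that $F_{\alpha e}>0$ for $x\ge x^*$ and all three types.

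Let
\[
S=S(t)=\big(t,\ (F_a)_{a\in B},\ (F_{ab})_{a,b\in B}\big).
\]
By a \emph{polynomial in $S$} we mean a polynomial in these entries and the three quantities $1/x_{\alpha p}$.

\begin{lemma}\label{fuchs}
All $F_a$ and $F_{ab}$, with indices of any size, are polynomials in $S$. The vector $\boldsymbol\xi=(\log z,(\xi_a)_{a\in B})$ satisfies, in each component $\beta$,
\begin{equation}\label{ode}
(h-\cU)\,\boldsymbol\xi'=h'\,(M\boldsymbol\xi+\mathbf c_\beta),
\end{equation}
where $\cU$ and $M$ are matrices of polynomials in $S$ and $\mathbf c_\beta$ is constant. If $S$ is treated as a free variable with $x_{\alpha p}\neq0$, the series $h$ and $\xi_a$, $a\in B$, converge for small $z\ne0$, locally uniformly in $S$.
\end{lemma}

The proof is in Appendix \ref{app:quad}.

\section{Following the Branch Point}\label{sec:branch}

\subsection{Positive solutions}
For a vector $v=(v_0,v_\tau,(v_a))$, put $V_\alpha=\sum_kv_{\alpha k}z^k$ and $c_{\beta l}=l\sum_jx_{\beta,l+j}v_{\beta j}$. Consider the linear equations
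\begin{gather}
v_\tau=\sum_kkx_{\alpha k}v_{\alpha k}\quad(\alpha=1,2,3),\qquad \lambda v_0+v_\tau=\sum_ax_av_a,\label{S}\\
(h_\alpha-\lambda)V_\alpha=\sum_kx_{\alpha k}v_{\alpha k}-\Big(\sum_bc_b\,\xi_b+v_0\,\xi_\tau\Big)_\alpha .\label{E}
\end{gather}
For a vector called $\psi$ we write $\Psi$ in place of $V$, and we set
\[
\eta_{\beta l}=\sum_j(l+j)\,x_{\beta,l+j}\,\psi_{\beta j},\qquad \cV=\psi_0\,\partial_\tau+\sum_b\eta_b\,\partial_b .
\]
Note that $c_{\beta l}=\eta_{\beta l}=0$ for $l\ge p_\beta$. We call $(u,\psi)$ a \emph{solution} at $t$ if $\psi$ satisfies \eqref{S} and \eqref{E} with $\lambda=u$, together with
\begin{gather}
-h'\Psi=\cV h+\psi_\tau,\label{L}\\
\psi_a\psi_b=\psi_0\big(\cV F_{ab}+\langle\omega_a\omega_b\Psi\rangle\big).\label{R}
\end{gather}
Explicitly, for $a=\alpha k$ and $b=\beta l$,
\begin{equation}\label{R2}
\langle\omega_a\omega_b\Psi\rangle=\delta_{\alpha\beta}\,\psi_{\alpha,k+l}+\sum_{i+j=k}iF_{b,\alpha i}\,\psi_{\alpha j}+\sum_{i+j=l}iF_{a,\beta i}\,\psi_{\beta j}.
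\end{equation}
These equations are homogeneous in $\psi$. Multiplying \eqref{R} for $a=1k$, $b=2l$ by $kl\,x_{1k}x_{2l}$ and summing gives
\begin{equation}\label{W}
\psi_\tau^2=\psi_0\,\cV W,\qquad W:=F_{\tau\tau}.
\end{equation}

Solutions arise from critical points of $h$. If $h'_\beta(z_*)=0$ and the series converge near $z_*$, then $u=h_\beta(z_*)$ and $\psi_\bullet=(\omega_\bullet)_\beta(z_*)$ form a solution (Appendix \ref{app:eval}). We can locate such a point only for small $q$. The advantage of the equations is that they can be continued in $t$, and that all terms of \eqref{R} have the same sign.

Let $\cP$ be the set of real $t$ with $x\ge x^*$ such that $F$ converges at some point whose coordinates are all strictly larger. A solution at $t\in\cP$ is \emph{positive} if $\psi_0>0$ and $\psi_a\ge0$ for all $a$.

\begin{lemma}\label{pos}
Let $(u,\psi)$ be a positive solution.
\begin{itemize}
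\item[(a)] All $\psi_a$ are positive, and $\Psi_\alpha$ has a radius of convergence $r_\alpha\in(0,\infty)$. The series $\sum_{k,l}F_{\alpha k,\beta l}z^kw^l$ converges for $|z|<r_\alpha$, $|w|<r_\beta$. The series $h_\alpha$ converges and decreases on $(0,r_\alpha]$, with $h_\alpha(r_\alpha)=u$ and
\begin{equation}\label{ur}
x_{\alpha p}\,r_\alpha^{-p}\le u\le2\sum_kkx_{\alpha k}\,r_\alpha^{-k}.
\end{equation}
\item[(b)] The function $h_\alpha-u$ has exactly $p_\alpha-e_\alpha$ zeros in $0<|z|<r_\alpha$, counted with multiplicity. We call them the inner zeros.
\item[(c)] If $t$ and $u$ stay bounded, then $r_\alpha$ and $\psi_a/\psi_\tau$, $a\in B$, stay bounded above and away from zero. In addition $\psi_0/\psi_\tau$, the numbers $(\xi_a^+)_\beta(r_\beta)$ for $a\in B$, and $S(t)$ stay bounded.
\end{itemize}
\end{lemma}

\subsection{Closing the equations}
The next statement shows that $\psi$ is a holomorphic function of finitely many quantities, even at a limit of positive solutions where $F$ is singular.

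\begin{proposition}\label{close}
Let $Y^\circ$ be a limit of points $(S(t),u)$ associated with positive solutions. There is a holomorphic map $Y\mapsto\psi(Y)=(\psi_0,1,(\psi_a)_{a\in B})$, defined on a full complex neighborhood of $Y^\circ$, with the following property. Every positive solution with $(S(t),u)$ in this neighborhood, normalized by $\psi_\tau=1$, has these components equal to $\psi(S(t),u)$.
\end{proposition}

The ray lies in $\cP$ by Lemma \ref{poly} below, whose proof is independent of this section.

\begin{proposition}\label{exist}
For $\tau_0$ sufficiently negative, there is a holomorphic function $u(t)$ near the part $\tau_0\le\tau<\tau_c$ of the ray, and a holomorphic family of solutions $(u,\psi)$ with
\[
\psi_0=1,\qquad \psi_\tau=\partial_\tau u,\qquad \psi_a=\partial_au\quad(a\in B).
\]
These solutions are positive at the points of $\cP$ near this part of the ray.
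\end{proposition}

\begin{proposition}\label{bound}
Along the ray, $(S(t),u(t))$ has a finite limit $Y^*$ as $\tau\uparrow\tau_c$.
\end{proposition}

In particular $W^*=W(t^*)$ is finite. This is false for fullerenes, and the proof uses \eqref{hyp}. The results of this section are proved in Appendix \ref{app:pos}.

\section{A String Equation and Map Counts}\label{sec:string}

\subsection{The string equation}
Proposition \ref{close} turns $\psi_0\cV$ into a holomorphic vector field near $Y^*$, and we use its flow to pass the critical point. Run backwards from $t^*$, this flow makes the inactive weights negative. We therefore need control of $F$ beyond its domain of absolute convergence.

\begin{lemma}\label{poly}
Let $K$ range over the unrooted maps of the family. Let $n=n(K)$ be the number of darts of $K$ and $w_K$ its contribution to $F(t^*)$. The terms of $F$ can be grouped as
\[
F(t)=F_0(t)+\sum_Kw_K\,e^{n\phi_K(t)} .
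\]
Here $F_0$ is a polynomial in $q$ and $x$. The functions $\phi_K-\tau$ are holomorphic and bounded, uniformly in $K$, for $\operatorname{Re}\tau<\tau_c+1$ and $x$ in a fixed complex neighborhood of $x^*$. They are real at real points, and $\phi_K(\tau,x^*)=\tau-\tau_c$. At $t^*$, the quantity $n\,\partial_a\phi_K$ equals $N_a(K)/x_a^*$ if $a$ is active, and is nonnegative otherwise.
\end{lemma}

\begin{theorem}\label{string}
There is a holomorphic function $g$ near $(W^*,x^*)$, real at real points, such that
\[
\tau=g\big(W(t),x\big)
\]
in a neighborhood of every point of the ray close to $t^*$. At $(W^*,x^*)$ one has $g_W=0$, $g_{WW}<0$, and $\partial_ag<0$ for all $a\in B$.
\end{theorem}

Lemma \ref{poly} is proved in Appendix \ref{app:comb} and Theorem \ref{string} in Appendix \ref{app:flow}. Let $\hat\tau(x)$ be the critical value of $g(\cdot,x)$. Solving for $W$ gives
\begin{equation}\label{sqrt}
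W=G\big(\sqrt{\hat\tau(x)-\tau},\,x\big),\qquad \partial_1G(0,x^*)<0,\qquad \partial_a\hat\tau(x^*)<0,
\end{equation}
with $G$ and $\hat\tau$ holomorphic. By Pringsheim's theorem, $e^{\hat\tau(x)}$ is the radius of convergence of $F$ for all $x\ge0$ near $x^*$.

\subsection{Map counts}
It remains to exclude other dominant singularities, which is done in Appendix \ref{app:comb}.

\begin{lemma}\label{aper}
Set the inactive weights to zero. If $|q_1|=q_c$ and $q_1^\varpi\ne q_c^\varpi$, then $F$ extends holomorphically, in $q$ and the active weights, to a neighborhood of $(q_1,x^*)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
At $x^*$ we have $[q^{2m}]W=2m\,A_m$. By \eqref{sqrt} and Lemma \ref{aper}, $W$ is a function of $q^\varpi$ with a single dominant singularity, which is of square root type. This holds uniformly for complex active weights near $x^*$. The transfer theorem \cite[Ch.~VI]{FS09} gives
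\[
A_m(x)=C(x)\,e^{-2m\hat\tau(x)}\,m^{-5/2}\big(1+O(1/m)\big)
\]
uniformly, with $C$ holomorphic and $C(x^*)>0$. This proves the first two assertions, since $x^*$ was arbitrary. For the third, take $x_a=x_a^*e^{i\theta_a/\sqrt m}$, divide by $A_m(x^*)$, and expand $\hat\tau$ to second order. The characteristic function converges to a Gaussian one, with $\nu_a=-2x_a^*\,\partial_a\hat\tau(x^*)>0$.
\end{proof}

\subsection{Comparison with known results}
Condition \eqref{hyp} cannot be weakened. If $\delta<0$, Euler's formula leaves finitely many maps. If $\delta=0$, it leaves boundedly many cells of non-maximal degree, which is the polynomial regime of \cite{Th98,ES18}.

Corollary \ref{span} reflects a known structure. Rossi \cite{Ro10} related $F$ to the genus zero Gromov--Witten theory of a sphere with three orbifold points, and hence to a Frobenius manifold in the sense of Dubrovin \cite{Du96}. In that language $u$ plays the role of a canonical coordinate, $\cV$ is proportional to the corresponding idempotent, and \eqref{ode} is the system for the periods. Equation \eqref{L} is a Loewner equation of the kind found in \cite{GT99}. Asymptotics were extracted from associativity equations in \cite{DI95}, for rational curves in the projective plane. These ideas guided our argument, although we use no result from those papers. The new steps are the bounds obtained from positivity and the continuation through the critical point.

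As a check, write $x_k,y_k,w_k$ for the weights of the three types. Up to terms obtained by permuting the types,
\[
F=qx_1y_1w_1+q^2\big(\tfrac12x_1^2y_2w_2+\cdots\big)+q^3\big(\tfrac13x_1^3y_3w_3+x_3y_1y_2w_1w_2+\cdots\big)+O(q^4).
\]
For $a=b=(1,1)$, Theorem \ref{quad} reads
\[
\sum_{\gamma,i,j}i\,x_{\gamma,i+j}F_{a,\gamma i}F_{a,\gamma j}=2F_{x_2}+\sum_jj\,x_jF_{x_1x_{j+1}} .
\]
Both sides equal $q^2(y_2w_1^2+w_2y_1^2)+3q^3x_1(y_3w_1w_2+w_3y_1y_2)+O(q^4)$.

\section{Conclusions}\label{sec:concl}

In the three families considered here, bounding or weighting the face degrees does not change the exponent, provided that negative curvature is allowed at all. The string equation used in \cite{ELT22} survives as the local relation $\tau=g(W,x)$.

Several questions remain open. We have no closed form for $C$ or $\mu$. Lemma \ref{poly} uses the fact that forbidden cells can be erased without creating forbidden degrees, so the theorem does not cover regular maps of valence 5 or more, or sets of face degrees such as $\{5,6,7\}$. Finally, our results concern the sphere. We expect the exponent $5(\mathrm{genus}-1)/2$ on other surfaces, with constants given by the Painlev\'e I recursion that appears in \cite{ELT22}. A proof along the present lines would require a version of \eqref{R} in higher genus.

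\appendix

\section{The Quadratic Identity and its Consequences}\label{app:quad}

\subsection{Proof of Theorem \ref{quad}}
Here all $x_{\alpha k}$ are indeterminates, and components lie in $\mathbb Q[x]((z^{-1}))[[q]]$. We first show that
\begin{equation}\label{mom}
[z^0]\,h_\alpha^m\ \text{ does not depend on }\alpha,\qquad m\ge0 .
\end{equation}
Let $F^{(j)}$ count hypermaps of genus $j$. By the Frobenius formula \cite{LZ04},
\[
Z:=\exp\sum_j\hbar^{2j-2}F^{(j)}=\sum_\lambda(\hbar q)^{|\lambda|}\frac{|\lambda|!}{\dim\lambda}\prod_{\alpha=1}^3s_\lambda(x_\alpha/\hbar),
\]
where the Schur functions are written in terms of power sums $\mathsf p_k$. Put $\varsigma(\epsilon)=2\sinh(\epsilon/2)$. The Schur functions are eigenfunctions of
\[
[z^0]\exp\Big(\sum_k\frac{\varsigma(k\epsilon)}k\,\mathsf p_kz^{-k}\Big)\exp\Big(\sum_k\varsigma(k\epsilon)\,z^k\frac{\partial}{\partial\mathsf p_k}\Big),
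\]
which is the bosonic form of the operator $\varsigma(\epsilon)\mathcal E_0(\epsilon)$ of \cite[\S2]{OP06}. Its action on $Z$ is therefore the same in each of the three sets of variables. Take $\epsilon=\hbar s$, divide by $Z$, and let $\hbar\to0$. The second exponential shifts $x_{\alpha k}$ by $\hbar^2skz^k+O(\hbar^4)$, so the limit is $[z^0]e^{sh_\alpha}$. This proves \eqref{mom}.

Next, $\langle\omega_c\xi_b\rangle=F_{bc}-F_{cb}=0$. If $f=f^+$, then $\langle f\xi_{\beta l}\rangle=-l^{-1}[z^l]f_\beta$. Subtracting the polar part and the constant term gives the following criterion.
\begin{equation}\label{crit}
\text{If }[z^0]f_\beta=f^0\text{ for all $\beta$ and }\langle f\xi_b\rangle=0\text{ for all $b$, then } f=f^0+\sum_{\beta,l}([z^{-l}]f_\beta)\,\omega_{\beta l}.
\end{equation}

Let $P=(P_1,P_2,P_3)$ be polynomials with sum zero, let $\dot P$ denote their derivatives, and write $P(h)=(P_\beta(h_\beta))_\beta$. By \eqref{mom}, $\langle P(h)\rangle=0$. Applying this to a primitive of $P$ and differentiating gives
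\begin{equation}\label{orth}
\langle P(h)\,\omega_b\rangle=0,\qquad\text{and so}\qquad\langle P(h)'\,\xi_b\rangle=0 .
\end{equation}
By \eqref{crit}, $P(h)'=Dh$ for the vector field $D=\sum_cD^c\partial_c$ with $D^{\beta l}=-l\,[z^{-l}]P_\beta(h_\beta)$.

Consider the tensor $Q=\sum_{a,b}\langle h\omega_a\xi_b\rangle\,dx_a\otimes dx_b$. Note that $[z^0](h\omega_a)_\beta=F_{\tau a}$ for each $\beta$. Together with \eqref{orth}, this gives
\[
Q(D,\partial_b)=\langle hP(h)'\xi_b\rangle=0,\qquad Q(\partial_a,D)=\big\langle h\omega_a\big(P(h)-[z^0]P(h)\big)\big\rangle=0 .
\]
Differentiating $Dh=P(h)'$ gives
\[
D\omega_a+\sum_c(\partial_aD^c)\,\omega_c=(\dot P(h)\omega_a)',\qquad D\xi_b+\sum_c(\partial_bD^c)\,\xi_c=\dot P(h)\omega_b-\kappa,
\]
where $\kappa=[z^0]\dot P(h)\omega_b$ has components of sum zero. The Lie derivative of $Q$ along $D$ therefore has entries
\[
\big\langle(h\dot P(h)\,\omega_a\xi_b)'\big\rangle-\langle h\omega_a\kappa\rangle=0 .
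\]

Suppose that $Q\ne0$, and let $q^nQ_n$ be its lowest term. It is homogeneous of weight $n$ in each type, when $x_{\alpha k}$ and $dx_{\alpha k}$ have weight $k$. So it is a polynomial tensor in the $3n$ variables with $k\le n$. It is invariant under the fields $D|_{q=0}$, and it vanishes when either argument is one of them.

Take $P=(\lambda^m,0,-\lambda^m)$ with $1\le m\le n$. At $q=0$, the field $D$ kills $x_{1k}$ for $k<m$ and sends $x_{1m}$ to $-mx_{1,1}^m$. For $m\ge2$ it is triangular, hence complete. The same holds in type 2 for $P=(0,\lambda^m,-\lambda^m)$. These flows bring any point with $x_{1,1}x_{2,1}\ne0$ to the locus where $x_{1k}=x_{2k}=0$ for all $k\ge2$. There the fields $D|_{q=0}$ and the $\partial_{3k}$ span the tangent space.

It remains to see that $Q(\partial_{3k},\partial_{3l})=0$ on this locus. In components 1 and 2 we have $h=O(1/z)$ and $\omega_{3k}\xi_{3l}=O(z^2)$, so they contribute nothing. The only hypermap whose first two permutations are trivial has one dart. So in component 3 we have $\omega_{3k}\xi_{3l}=-z^{-k-l}/l$, while $h_3^+$ is a multiple of $z$, and this contributes nothing either. Hence $Q_n=0$, a contradiction. \qed

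\subsection{Proof of Corollary \ref{span}}
The constant terms follow from $[z^0]h_\beta^2=2F_\tau$ by differentiation and integration by parts. We check the other hypothesis of \eqref{crit}. For $h\omega_a$ it is Theorem \ref{quad}. For $h'\xi_a$ it follows from $\langle h'\xi_a\xi_b\rangle=-\langle h\omega_a\xi_b\rangle-\langle h\omega_b\xi_a\rangle$.

For the third triple, write $\xi_{ab}=\partial_b\xi_a$ and apply $\partial_b$ to $\langle h\omega_a\xi_c\rangle=0$:
\[
\langle\omega_a\omega_b\xi_c\rangle+\langle h\,\xi_{ab}'\,\xi_c\rangle+\langle h\,\omega_a\xi_{bc}\rangle=0 .
\]
The first two terms are symmetric in $a,b$. So the last is symmetric in all three indices, and it equals $\langle h\,\omega_c\xi_{ab}\rangle$. The last two terms then add up to $-\langle h'\xi_{ab}\xi_c\rangle$. \qed

\subsection{Evaluation at a point}\label{app:eval}
For $f$ as in Corollary \ref{span} and a vector $v$, put $v(f)=v_0f^0+\langle fV\rangle$. If $v_\bullet=\ell(\omega_\bullet)$ for a linear functional $\ell$, the corollary says that $v(f)=\ell(f)$.

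The equation $v(h\omega_a)=\lambda v_a$, for $a=\alpha k$, reads
\[
[z^k](h_\alpha-\lambda)V_\alpha=-\sum_bc_bF_{ab}-v_0F_{\tau a}.
\]
This is the coefficient of $z^k$ in \eqref{E}, whose polar and constant parts hold identically. In the same way, $\psi(h'\xi_a)=0$ gives the positive powers in \eqref{L}. The polar part of \eqref{L} holds identically, and its constant term is part of \eqref{S}. Finally,
\[
\psi(\omega_a\omega_b-h'\xi_{ab})=\cV F_{ab}+\langle\omega_a\omega_b\Psi\rangle .
\]
Together with \eqref{hom}, this shows that evaluation at a critical point of $h_\beta$ gives a solution. It also shows that $\ell(\omega_\bullet)$ satisfies \eqref{E} whenever $\ell$ kills all $(h-\lambda)\omega_a$.

\subsection{Proof of Lemma \ref{fuchs}}
Let $a=\alpha k\in B$. There are unique $M_{a,\alpha j}$, $j\le k$, such that $h\omega_a-h'\sum_jM_{a,\alpha j}\xi_{\alpha j}$ has a pole of order at most $p_\beta$ in each component $\beta$. They depend only on $x$, and $M_{aa}=k/p_\alpha$. By Corollary \ref{span}, this difference is a combination of $\omega_0$ and the $\omega_b$, $b\in B$, with coefficients polynomial in $S$. This gives row $a$ of \eqref{ode}. By \eqref{hom},
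\[
h=\sum_ax_a\omega_a-\sum_kkx_{1k}\omega_{1k}-\mathbf 1_1h',
\]
which gives row 0. So $M$ is triangular with nonnegative diagonal.

In component $\beta$, use the variable $\zeta=(x_{\beta p}/h)^{1/p}=z+O(z^2)$, and write $\boldsymbol\xi=\mathbf e_0\log\zeta+\sum_{m\ge-p}X_m\zeta^m$. The $X_m$ with $m\le0$ depend only on $x$. For $m\ge1$, equation \eqref{ode} gives
\[
(m+pM)X_m=x_{\beta p}^{-1}\,\cU\big((m-p)X_{m-p}+\delta_{mp}\mathbf e_0\big).
\]
Hence $X_m$ is a polynomial in $S$, and $|X_m|\le C^m$ locally uniformly. The entry $\log z$ of $\boldsymbol\xi$ gives $z$ as a series in $\zeta$. Inverting it proves the claims for $h$ and for $\xi_a$, $a\in B$. Finally, the expansion of $h\omega_{\alpha k}$ in Corollary \ref{span} expresses $\omega_{\alpha,k+p}$ through lower indices of type $\alpha$ and indices in $B$. The remaining $F_{ab}$ follow by induction. \qed

\section{Positive Solutions}\label{app:pos}

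By Lemma \ref{fuchs}, all the series $F_a,F_{ab}$ converge near each point of $\cP$.

\subsection{Proof of Lemma \ref{pos}}
(a) Take $\psi_0=1$. The coefficient of $z^k$ in \eqref{E} writes $u\psi_{\alpha k}$ as a sum of nonnegative terms. In particular
\begin{equation}\label{harn}
u\,\psi_{\alpha e}\ge\psi_0F_{\tau,\alpha e},\qquad u\,\psi_{\alpha,k+e}\ge F_{\alpha e}\,\psi_{\alpha k},\qquad u\,\psi_{\alpha k}\ge x_{\alpha p}\,\psi_{\alpha,k+p}.
\end{equation}
So $u>0$, all $\psi_a>0$, and $r_\alpha<\infty$. By \eqref{R} and \eqref{R2}, $\psi_{\alpha,k+l}\le\psi_{\alpha k}\psi_{\alpha l}$. Fekete's lemma gives $r_\alpha>0$ and $\psi_{\alpha k}\ge r_\alpha^{-k}$, so $\Psi_\alpha(z)\to\infty$ as $z\uparrow r_\alpha$.

The last sum in \eqref{R2} shows that $\psi_a\Psi\ge\omega_a^+\Psi$ coefficientwise. Hence $(\omega_a^+)_\beta(r_\beta)\le\psi_a$, which gives the convergence of the double series. By \eqref{hom}, the components $\beta$ of $\omega_\tau$, $h$ and $h'$ converge at $r_\beta$.

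By \eqref{L}, $h_\alpha'<0$ on $(0,r_\alpha)$. The right side of \eqref{E} is bounded as $z\uparrow r_\alpha$, so $h_\alpha(r_\alpha)=u$. Since $h_\alpha'(r_\alpha)\le0$, we have $h^+_\alpha(r_\alpha)\le\sum_kkx_{\alpha k}r_\alpha^{-k}$, and \eqref{ur} follows.

(b) The numbers $u^{-1}r_\alpha^k\,[z^k]h_\alpha$ form the step law of a random walk. Its mean is nonpositive, its lowest step is $-p$, and its support generates $e\mathbb Z$. The Wiener--Hopf factorization \cite[Ch.~XII, XVIII]{Fe71} gives
\[
1-h_\alpha/u=(1-\chi_+)(1-\chi_-),\qquad 0<|z|\le r_\alpha .
\]
Here $\chi_+$ is the generating series, in $z/r_\alpha$, of the weak ascending ladder height, so $|\chi_+|<1$ for $|z|<r_\alpha$. The series $\chi_-$ is that of the strict descending ladder height. It is a polynomial of degree $p$ in $r_\alpha/z$ with nonnegative coefficients of sum one. So the $p$ zeros of $1-\chi_-$ lie in $|z|\le r_\alpha$. Those on the circle are the $e$ roots of $z^e=r_\alpha^e$, and they are simple.

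(c) The bounds on $r_\alpha$ follow from \eqref{ur} and $F_{\alpha e}r_\alpha^e\le u$. Now take $\psi_\tau=1$. By \eqref{harn}, the $\psi_a$ with $a\in B$ of a given type are comparable. By \eqref{S} they are comparable to 1, and then $\psi_0$ is bounded. In particular $c_{\alpha k}$ is bounded above and below for $k<p_\alpha$.

For $0<z<r_\beta$ the left side of \eqref{E} is nonnegative. Therefore
\[
\sum_bc_b\,(\xi_b^+)_\beta(z)\le\sum_lx_{\beta l}\psi_{\beta l}+\sum_lc_{\beta l}\,z^{-l}/l .
\]
Letting $z\uparrow r_\beta$ bounds $(\xi^+_{\alpha k})_\beta(r_\beta)$ for $k<p_\alpha$. Counting darts and cells gives $x_{\alpha p}F_{\alpha p,b}\le F_{\tau b}/p_\alpha$ and $F_{\tau b}\le\sum_ax_aF_{ab}$. Hence
\[
\delta\,F_{\tau b}\le\sum_\alpha\sum_{k<p_\alpha}x_{\alpha k}F_{\alpha k,b}.
\]
This bounds $\xi_\tau$, and then $\xi^+_{\alpha p}$, at $r_\beta$. The bound on $S$ follows, since $F_b\le F_{\tau b}$. \qed

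\subsection{Proof of Proposition \ref{close}}\label{app:close}
Write $Y^\circ=(S^\circ,u^\circ)$, and let $h^\circ,\xi_a^\circ$ be the series that Lemma \ref{fuchs} attaches to $S^\circ$. Take positive solutions with $(S,u)\to Y^\circ$, and a subsequence along which $r_\alpha\to r_\alpha^\circ$. By Lemma \ref{pos}(c), $h$ and $\xi_a$ converge to $h^\circ$ and $\xi^\circ_a$ locally uniformly in $0<|z|<r_\alpha^\circ$.

So $h_\alpha^\circ$ is decreasing and at least $u^\circ$ on $(0,r^\circ_\alpha)$. By Fatou's lemma it equals $u^\circ$ at $r_\alpha^\circ$. This determines $r^\circ_\alpha$, so no subsequence was needed. The proof of Lemma \ref{pos}(b) applies to $h^\circ$. Choose $\rho_\alpha<r_\alpha^\circ$ such that the circle $|z|=\rho_\alpha$ surrounds the inner zeros of $h_\alpha^\circ-u^\circ$ and avoids the zeros of $\det(h^\circ_\alpha-\cU^\circ)$. For positive solutions near $Y^\circ$ we have $\rho_\alpha<r_\alpha$, and by Hurwitz's theorem the circle surrounds their inner zeros.

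\emph{The data on the circles depend holomorphically on $S$.} This is true at a small base point $z$ by Lemma \ref{fuchs}. Where $\det(h-\cU)\ne0$, put $\mathbf y=(h-\cU)^{-1}(M\boldsymbol\xi+\mathbf c_\alpha)$. Since $\omega_0=1$, equation \eqref{ode} forces $y_0\neq0$ and becomes the regular system
\[
h'=1/y_0,\qquad \boldsymbol\xi'=\mathbf y/y_0 .
\]
Integrate it from the base point to the circle and once around, along a path on which $\det(h^\circ_\alpha-\cU^\circ)\ne0$. The result is holomorphic in $S$ on a full neighborhood of $S^\circ$. For positive solutions it gives the true values of $h$ and $\xi_a$. It also gives $\xi_\tau$, by \eqref{hom}.

\emph{A linear system for $\psi$.} Given $v=(v_0,v_\tau,(v_a)_{a\in B})$, define $V_\alpha$ by \eqref{E}. Let $\mathcal A(S,\lambda)v$ consist of the four defects
\[
\Delta_\alpha=v_\tau-\sum_kkx_{\alpha k}v_{\alpha k},\qquad \Delta_0=\lambda v_0+v_\tau-\sum_ax_av_a
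\]
and of the integrals
\[
\oint_{|z|=\rho_\alpha}V_\alpha\,z^{j-1}dz,\qquad j=0,e,\dots,p-2e .
\]
This is a linear map $\mathbb C^{|B|+2}\to\mathbb C^{|B|+1}$, holomorphic in $(S,\lambda)$ near $Y^\circ$. For the true series, the integrals are linear coordinates for the principal parts of $V_\alpha$ at the zeros of $h_\alpha-\lambda$ inside the circle. Since $\Psi_\alpha$ has no pole there, every nearby positive solution lies in $\ker\mathcal A(S,u)$.

It suffices to prove that $\mathcal A(Y^\circ)$ is onto. Its kernel is then a line that varies holomorphically, and Lemma \ref{pos}(c) shows that $v_\tau\ne0$ on it.

\emph{Surjectivity.} For a polynomial $f$ in $z^e$, define a vector by
\[
\mathbf r_\alpha(f)_\bullet=\sum\Res\ \frac{f\,(\omega_\bullet)_\alpha}{h_\alpha-\lambda}\,\frac{dz}z ,
\]
the sum being over the zeros of $h_\alpha-\lambda$ inside the circle. First let $S$ come from a positive solution. By Appendix \ref{app:eval} this vector satisfies \eqref{E}, so its series $V$ is found by summing over all indices. The terms $z^{-k}$ of the $\omega_{\alpha k}$ sum to a Cauchy kernel. The other terms sum to a function holomorphic in the disc of radius $r_\beta$, by Lemma \ref{pos}(a). It follows that $V+\mathbf 1_\alpha f/(h-\lambda)$ has no poles inside the circles. This property passes to the limit $S^\circ$. So the vectors $\mathbf r_\alpha(f)$ produce arbitrary values of the integrals.

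Let $\mathbf a$ be the unit vector in the coordinate $v_\tau$. Let $\mathbf b_\alpha$ be $\mathbf r_\alpha(1)$ with $1/x_{\alpha p}$ added to the coordinate $\alpha p$. This addition changes $V$ by $\mathbf 1_\alpha/(h-\lambda)$, so all integrals vanish on $\mathbf a$ and $\mathbf b_\alpha$. By \eqref{hom} and the argument principle, $\mathbf r_\alpha(1)$ has $\Delta_\beta=(p_\alpha-e_\alpha)\delta_{\alpha\beta}$ and $\Delta_0=0$. Hence
\begin{equation}\label{def}
\Delta_\beta(\mathbf a)=\Delta_0(\mathbf a)=1,\qquad \Delta_\beta(\mathbf b_\alpha)=-e_\alpha\delta_{\alpha\beta},\qquad \Delta_0(\mathbf b_\alpha)=-1 .
\end{equation}
These four defect vectors are independent, because $\sum_\alpha1/e_\alpha\ne1$. \qed

\subsection{Proof of Proposition \ref{exist}}
We use the following \emph{extension principle}. Suppose that a germ $u$ at $t_1$ satisfies $du=\vartheta(t,u)$, where $\vartheta$ is holomorphic and bounded on a ball about $(t_1,u(t_1))$. Integrating along lines through $t_1$ extends $u$ to a ball whose radius depends only on the first ball and the bound.

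Start at $x_a=x_a^*+1$, $a\in B$, with $q=e^{\tau_0}$ small. All our series converge for $0<|z|\le 2c/q$, with $c>0$ independent of $q$, and $F_{3e}\ge c'q^{e}$. So $h_3'$ is negative near 0 and positive at $z=c/q$. Since $h_3''>0$, there is a nondegenerate positive critical point. By Appendix \ref{app:eval} it gives a holomorphic family of solutions with the stated derivatives, and these solutions are positive.

We continue this family along the segment to $(\tau_0,x^*)$ and then up the ray. The components $\psi_a$ with $a\notin B$ are determined by \eqref{E}, and all equations persist under analytic continuation.

Positivity is an open condition in $\cP$. Indeed, the $\psi_a$ with $a\in B$ are strictly positive by Lemma \ref{pos}(a). Equation \eqref{R}, with $b\in B$ of a type different from that of $a$, then gives $\psi_a\ge0$ for all $a$ by induction on the degree.

Suppose that we have continued positively up to a point $t^\circ$ of the path, not included. Let $m$ be the largest $\psi_a$ with $a\in B$. By \eqref{L}, $\psi_{\alpha j}\le C(1+m)$ for $j\le2p$. Then \eqref{R} with $a=b$ gives $m^2\le C(1+m)$. So $du$ is bounded and $u$ has a limit. Proposition \ref{close} applies at this limit, where its component $\psi_0$ is nonzero. It gives
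\begin{equation}\label{du}
\psi_0\,du=d\tau+\sum_{a\in B}\psi_a\,dx_a,\qquad \psi=\psi(S(t),u).
\end{equation}
This holds at points of $\cP$ near the last part of the path, and hence at nearby complex points. The extension principle continues $u$ through $t^\circ$, where the solution is positive by continuity. \qed

\subsection{Proof of Proposition \ref{bound}}
Let $\Pi$ be the product of the inner zeros of $h_1-u$. We claim that
\begin{equation}\label{inv}
e^\tau\,r_2\,r_3/|\Pi|\quad\text{is constant on the ray.}
\end{equation}
We work near a point of the ray, with the notation of Appendix \ref{app:close}, where $r_\beta$ was shown to be continuous. Let $\lambda=u+\epsilon$ with $\epsilon>0$ small. Let $z_\beta\in(\rho_\beta,r_\beta)$ solve $h_\beta(z_\beta)=\lambda$, and let $\Pi(\lambda)$ be the product of the zeros of $h_1-\lambda$ inside the circle. Put
\[
\Lambda(\tau,\lambda)=\tau+\log\frac{z_2z_3}{|\Pi(\lambda)|},\qquad
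v_\bullet=\sum_{\beta=2,3}\frac{(\omega_\bullet)_\beta(z_\beta)}{h_\beta'(z_\beta)}-\mathbf a_\bullet-(\mathbf b_1)_\bullet .
\]
Implicit differentiation gives $v_0=\partial_\lambda\Lambda$ and $v_\tau=-\partial_\tau\Lambda$. The series $V$ of this vector has no poles inside the circles. Its defects vanish by \eqref{hom} and \eqref{def}, since $e_1=1$. So $v\in\ker\mathcal A(S,\lambda)$, and therefore $v_\tau=v_0(\partial_\tau u+O(\epsilon))$. Hence
\[
\frac d{d\tau}\Lambda(\tau,u(\tau)+\epsilon)=O(\epsilon\,|v_0|).
\]
As $h_\beta$ is convex in $\log z$, we have $\epsilon/|h_\beta'(z_\beta)|\le\log(r_\beta/z_\beta)$. So $\epsilon|v_0|$ is bounded and tends to 0 with $\epsilon$. Integrating in $\tau$ and letting $\epsilon\to0$ proves \eqref{inv}.

Since $|\Pi|\le r_1^{p_1-1}$, we obtain $r_2r_3\le Cr_1^{p_1-1}$ for $\tau_0\le\tau<\tau_c$. When $u$ is large, \eqref{ur} gives $r_\alpha\asymp u^{-1/p_\alpha}$, and the inequality becomes $u^\delta\le C$. So $u$ is bounded, and by Lemma \ref{pos}(c) so is $S$. Both are monotone in $\tau$. \qed

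\section{The Flow Through the Critical Point}\label{app:flow}

This appendix proves Theorem \ref{string}. Let $\psi=\psi(Y)$ be given by Proposition \ref{close} near $Y^*$, with $\psi_\tau=1$ and higher components determined by \eqref{E}. Let $\bv=(\psi_0,(\eta_a)_{a\in B})$. Define a holomorphic vector field near $Y^*$ by
\begin{equation}\label{flow}
\begin{gathered}
\dot t=\psi_0\bv,\qquad \dot F_a=\psi_0\Big(\psi_0F_{\tau a}+\sum_b\eta_bF_{ab}\Big),\\
\dot F_{ab}=\psi_a\psi_b-\psi_0\langle\omega_a\omega_b\Psi\rangle,\qquad \dot u=\psi_0+\sum_b\eta_b\psi_b .
\end{gathered}
\end{equation}
Let $\Phi_s$ be its flow, and let $\pr$ be the projection to $t$. Near points of the ray close to $t^*$, equations \eqref{R} and \eqref{du} show that the field is tangent to the graph of $t\mapsto(S(t),u(t))$. On this graph $\dot W=1$, by \eqref{W}.

\subsection{The backward flow enters the domain of $F$}
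At $Y^*$ we have $\psi_0\ge0$, and $\eta_{\alpha k}>0$ for $k<p_\alpha$ by Lemma \ref{pos}(c). A map with $n$ darts has $n+2$ cells, so at least $\delta n$ of them have degree less than the maximum $p_\alpha$. By Lemma \ref{poly}, $d\phi_K(t^*)\,\bv(Y^*)$ is therefore bounded below by a positive constant independent of $K$. For small $c>0$, the open convex cone
\[
\mathcal C=\big\{\mathbf y:\ \sup\nolimits_K\operatorname{Re}\,d\phi_K(t^*)\,\mathbf y<-2c|\mathbf y|\big\}
\]
thus contains $-\partial_\tau$, and contains $-\bv(Y)$ for $Y$ near $Y^*$. Let $\cO$ be the intersection of $t^*+\mathcal C$ with a small ball about $t^*$. On $\cO$ we have
\begin{equation}\label{decay}
\operatorname{Re}\phi_K(t)\le-c\,|t-t^*| .
\end{equation}
So $F$ is holomorphic on $\cO$. Since $\sum_Kn^2w_K=W^*<\infty$, we also have $W(t)\to W^*$ as $t\to t^*$ in $\cO$.

Fix a small $s_0>0$. For $\tau$ close to $\tau_c$, let $Y_\tau$ be the point of the graph above $(\tau,x^*)$. Put $\gamma_\tau(s)=\pr\Phi_sY_\tau$ for $-s_0\le s\le0$. The trajectory and $\psi_0$ are real for small $|s|$, hence for all $s$ by analyticity. As long as $\psi_0\ge0$, the curve $\gamma_\tau$ stays in $\cO$. By analytic continuation, the $S$-component of $\Phi_sY_\tau$ is then $S(\gamma_\tau(s))$, and
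\begin{equation}\label{time}
W(\gamma_\tau(s))=W(\tau,x^*)+s .
\end{equation}
This forces $\dot\gamma_\tau\ne0$, so $\psi_0$ never vanishes on $[-s_0,0]$.

Let $\tau\uparrow\tau_c$. Along $\gamma(s)=\pr\Phi_sY^*$ we get $\psi_0\ge0$. If $\psi_0$ vanished identically there, $\gamma_\tau(-s_0)$ would tend to $t^*$ within $\cO$, contradicting \eqref{time}. So for some integer $j\ge0$,
\begin{equation}\label{order}
\psi_0\asymp|s|^j,\qquad \epsilon:=|\gamma(s)-t^*|\asymp|s|^{j+1}\qquad(s\uparrow0).
\end{equation}
For $s<0$ it follows that $\gamma(s)\in\cO$, that $W(\gamma(s))=W^*+s$, and as before that $\psi_0>0$.

By \eqref{du} and the extension principle, $u$ continues along $\gamma_\tau$ to a ball about $\gamma_\tau(-s_0)$ whose radius does not depend on $\tau$. The continuations agree for nearby $\tau$. We thus obtain a single function $u$ near $\gamma(-s_0)$, and the graph of $(S,u)$ there contains $\Phi_{-s_0}Y^*$.

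Transport this graph by the flow. The result is a complex manifold $X$ through $Y^*$, of dimension $|B|+1$. Near $Y_\tau$, and near $\Phi_sY^*$ for $s<0$, it is the graph of $(S,u)$. By analytic continuation, \eqref{L}, \eqref{du} and $\dot W=1$ hold on $X$.

\subsection{The Jacobian of the projection}
We first show that the third derivatives of $F$ at $\gamma(s)$ are $O(1/\psi_0)$. Put $\Theta=\sum_Kw_Kn^2\min(1,n\epsilon)$. By \eqref{decay}, these derivatives are $O(\Theta/\epsilon)$. At $\gamma(s)$ the $\phi_K$ are real, with $\partial_\tau\phi_K=1+O(\epsilon)$ and $\partial_\tau^2\phi_K=O(\epsilon)$. Hence
\[
|s|=W^*-W(\gamma(s))=\sum_Kw_Kn^2\big(1-e^{n\phi_K}\big)+O(\epsilon)\ge c'\Theta-C\epsilon .
\]
So $\Theta=O(|s|)$, and the claim follows from \eqref{order}.

Choose coordinates $(s,y)$ on $X$ in which the field \eqref{flow} is $\partial_s$. The Jacobian of $\pr$ is $J=\psi_0\det(\bv,\partial_y\pr)$. Along $\gamma$, Liouville's formula gives
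\[
\dot J/J=\operatorname{div}(\psi_0\bv)=\dot\psi_0/\psi_0+\psi_0\operatorname{div}\bv,
\]
where the divergence is taken in $t$. The vector $\bv$ is a holomorphic function of $(S,u)$, and the $t$-derivatives of $S$ and $u$ are $O(1/\psi_0)$. So the last term is bounded, and $J/\psi_0$ does not vanish at $Y^*$.

If $\psi_0(Y^*)\neq0$, then $\pr$ is a local biholomorphism and $W$ extends across $t^*$. This contradicts Pringsheim's theorem. Therefore $\psi_0(Y^*)=0$, and $d\pr$ has corank one at $Y^*$, with kernel spanned by $\partial_s$. By \eqref{du}, its image is the hyperplane $d\tau+\sum_a\psi_adx_a=0$.

Since $\dot W=1$, the functions $(W,x)$ are coordinates on $X$, and we may write $\tau=g(W,x)$. The function $g$ is real because $W(t)$ is real near the ray. At $Y^*$ we have $\partial_ag=-\psi_a<0$. Moreover $g_W$ is the Jacobian of $\pr$ in these coordinates, so it is $\psi_0$ times a nonvanishing function.

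\subsection{Nondegeneracy}
\emph{First, $d\psi_0\neq0$ on $X$ at $Y^*$.} Suppose otherwise. The exterior derivative of \eqref{du} gives $\sum_ad\psi_a\wedge dx_a=0$ at $Y^*$. Contracting with $\partial_s$ gives $\dot\psi_a=0$ for all $a\in B$, and also $\dot\psi_0=0$. By \eqref{flow}, at $Y^*$ we have
\[
\dot x=0,\qquad \dot F_{ab}=\psi_a\psi_b,\qquad \dot u=\sigma:=\sum_b\eta_b\psi_b=2\sum_bc_b\psi_b>0 .
\]
Let $o=(1,1)$. The coefficients of $z$ in the first components of \eqref{E} and \eqref{L} are
\begin{align*}
\sum_kx_{1k}\,\psi_{1,k+1}&=u\,\psi_o-\sum_bc_bF_{bo}-\psi_0F_{\tau o},\\
\sum_kkx_{1k}\,\psi_{1,k+1}&=\sum_b\eta_bF_{bo}+\psi_0F_{\tau o}.
\end{align*}
Differentiating along the flow at $Y^*$ gives
\[
x_{1d}\,\dot\psi_{1,d+1}=\tfrac12\sigma\psi_o,\qquad d\,x_{1d}\,\dot\psi_{1,d+1}=\sigma\psi_o .
\]
Hence $d=2$, which contradicts \eqref{hyp}. So $g_{WW}$ and the $g_{Wa}$ do not all vanish at $Y^*$.

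\emph{Second, $g_{Wa}^2\le C|g_{WW}|$ at $Y^*$.} By Lemma \ref{poly},
\[
W=\partial_\tau^2F_0+\sum_Kn^2w_Ke^{n\tilde\phi_K},\qquad \tilde\phi_K=\phi_K+\frac1n\log\Big((\partial_\tau\phi_K)^2+\frac1n\,\partial_\tau^2\phi_K\Big).
\]
The $\tilde\phi_K$ are real at real points, uniformly bounded near $t^*$, and equal to $\tau-\tau_c$ on the ray. So on the ray the Hessian $H$ of $W$ is a positive semidefinite form plus an error $O(W_\tau)=O(1/g_W)$.

Put $\mathbf y=\partial_a+g_a\partial_\tau$, so that $dW(\mathbf y)=0$. Differentiating $\tau=g(W,x)$ twice gives
\[
H(\mathbf y,\mathbf y)=-\frac{g_{aa}}{g_W},\qquad H(\mathbf y,\partial_\tau)=-\frac{g_{Wa}}{g_W^2},\qquad H(\partial_\tau,\partial_\tau)=-\frac{g_{WW}}{g_W^3}.
\]
Apply the Cauchy--Schwarz inequality to the semidefinite part and multiply by $g_W^4$. Letting $\tau\uparrow\tau_c$ gives the claim.

The two steps show that $g_{WW}\ne0$ at $Y^*$. It is negative because $\tau<\tau_c$ on the ray. \qed

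\section{Two Local Surgeries}\label{app:comb}

\subsection{Proof of Lemma \ref{poly}}
A hypermap with degrees in $B$ is a map that may have dangling half-edges. Define its \emph{kernel} $K$ as follows. Erase the dangling half-edges. In cases (I) and (II), then prune leaves repeatedly and smooth the vertices of degree 2. The procedure degenerates only for hypermaps with at most two faces. These have at most $2d$ darts, and they make up $F_0$. Otherwise $K$ belongs to the family, since degrees have not increased.

Call \emph{sites} the edges of $K$ in cases (I) and (II), and its corners in case (III). A hypermap with kernel $K$ is obtained by decorating some sites. A decoration replaces an edge by a path carrying trees, or fills a corner with dangling half-edges. Each site has boundedly many possible decorations, and each decoration contains an inactive cell. The total contribution of $K$ is
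\[
w_K\,e^{n(\tau-\tau_c)}\prod_{a\text{ active}}(x_a/x_a^*)^{N_a(K)}\cdot\Xi_K,
\]
where $\Xi_K$ is the sum of the relative weights of all decorations of $K$.

Call two sites adjacent if they lie on a common face or, in case (III), at a common vertex. This graph has bounded degree. The relative weight factorizes over the connected components of the set of decorated sites. If the inactive weights have modulus at most $\epsilon$, a component with $m$ sites has total weight at most $(C\epsilon)^m$ in modulus.

So $\Xi_K$ is the partition function of a polymer model. The theorem of Koteck\'y and Preiss \cite{KP86} implies the following: on a graph of bounded degree, if connected sets of $m$ sites have weight at most $\epsilon_0^m$, with $\epsilon_0$ small in terms of the degree, then the partition function has a holomorphic logarithm bounded by a constant times the number of sites. Hence $\log\Xi_K=O(n)$ for small $\epsilon$, uniformly in $K$. Finally, $\Xi_K=1$ when the inactive weights vanish, and its first derivatives in these weights are nonnegative at $t^*$. \qed

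\subsection{Proof of Lemma \ref{aper}}
Call a face of degree 1 a \emph{monogon}. By \eqref{sqrt}, multiplying $x_{1,1}$ by a number $\theta<1$ close to 1 strictly increases the radius of convergence. For a map with fewer than $\epsilon n$ monogons we have $1\le\theta^{N_{1,1}-\epsilon n}$. So for small $\epsilon$, the contribution of such maps to $F$ converges beyond $q_c$.

Define the \emph{insertion} of a gadget at a dart as follows.
\begin{itemize}
\item[(I)] Subdivide its edge, and attach on the left a bridge ending in an empty loop.
\item[(II)] Subdivide its edge, and attach on the left an empty loop.
\item[(III)] Put an empty loop in the corner following the dart.
\end{itemize}
An insertion adds $\varpi$ darts. Apart from finitely many maps, every monogon belongs to a gadget carried by some dart, and removing this gadget gives a map of the family.

Call two darts \emph{neighbors} if they have the same vertex or if their edges border a common face. Each dart has boundedly many neighbors, and these include the darts of any gadget it carries. Give every dart an independent uniform label in $\{0,+,-\}$. Call a dart a \emph{switch} if all its neighbors have label 0 and one of the following holds:
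\begin{itemize}
\item it has label $+$ and carries a gadget;
\item it has label $-$ and insertion there respects the degree bounds.
\end{itemize}
To \emph{flip} a switch, remove or insert the gadget and reverse the sign, giving label 0 to new darts.

A flip does not affect the vertex or the faces of any other dart with nonzero label. It therefore preserves the set of switches, and distinct flips commute. So the labelled maps fall into classes, and a class with $m$ switches contributes
\begin{equation}\label{class}
w\,q^{n_0}\prod_{i=1}^m(1+\kappa_iq^\varpi)
\end{equation}
to $F$. Here $wq^{n_0}$ is the weight of its smallest member, including the factor $3^{-n_0}$ for the labels. At $x^*$, the $\kappa_i$ lie in a fixed finite set of positive numbers.

A large map with at least $\epsilon n$ monogons has linearly many gadget-carrying darts with disjoint neighborhoods. These are switches independently, with probability bounded below. For small $\epsilon'$, such a map has fewer than $\epsilon'n$ switches only with exponentially small probability. So the sum over classes with $m<\epsilon'n_0$ converges absolutely beyond $q_c$, also for $x$ near $x^*$.

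For the other classes, we use $|1+\kappa_iq_1^\varpi|\le(1-c)(1+\kappa_iq_c^\varpi)$ with $c>0$. For $(q,x)$ near $(q_1,x^*)$, the modulus of \eqref{class} is then at most its value at $(q',x^*)$, for a fixed $q'<q_c$. The sum over these classes converges uniformly as well. \qed

\begin{thebibliography}{KSW96b}

\bibitem[BC94]{BC94} E. A. Bender and E. R. Canfield, {\em The number of degree-restricted rooted maps on the sphere}, SIAM J. Discrete Math. {\bf 7}, 9-15 (1994).

\bibitem[BDG04]{BDG04} J. Bouttier, P. Di Francesco, and E. Guitter, {\em Planar maps as labeled mobiles}, Electron. J. Combin. {\bf 11}, R69 (2004).

\bibitem[BIZ80]{BIZ80} D. Bessis, C. Itzykson, and J. B. Zuber, {\em Quantum field theory techniques in graphical enumeration}, Adv. Appl. Math. {\bf 1}, 109-157 (1980).

\bibitem[CDK19]{CDK19} G. Collet, M. Drmota, and L. D. Klausner, {\em Limit laws of planar maps with prescribed vertex degrees}, Combin. Probab. Comput. {\bf 28}, 519-541 (2019).

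\bibitem[DI93]{DI93} P. Di Francesco and C. Itzykson, {\em A generating function for fatgraphs}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 59}, 117-139 (1993).

\bibitem[DI95]{DI95} P. Di Francesco and C. Itzykson, {\em Quantum intersection rings}, in The Moduli Space of Curves, Progr. Math. 129, Birkh\"auser, 1995.

\bibitem[DNY22]{DNY22} M. Drmota, M. Noy, and G.-R. Yu, {\em Universal singular exponents in catalytic variable equations}, J. Combin. Theory Ser. A {\bf 185}, 105522 (2022).

\bibitem[Du96]{Du96} B. Dubrovin, {\em Geometry of 2D topological field theories}, in Integrable Systems and Quantum Groups, Lecture Notes in Math. 1620, Springer, 1996.

\bibitem[ELT22]{ELT22} N. Ercolani, J. Lega, and B. Tippings, {\em Multiple scale asymptotics of map enumeration}, arXiv:2210.00668 (2022).

\bibitem[ES18]{ES18} P. Engel and P. Smillie, {\em The number of convex tilings of the sphere by triangles, squares, or hexagons}, Geom. Topol. {\bf 22}, 2839-2864 (2018).

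\bibitem[Fe71]{Fe71} W. Feller, {\em An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem[FS09]{FS09} P. Flajolet and R. Sedgewick, {\em Analytic Combinatorics}, Cambridge University Press, 2009.

\bibitem[GT99]{GT99} J. Gibbons and S. P. Tsarev, {\em Conformal maps and reductions of the Benney equations}, Phys. Lett. A {\bf 258}, 263-271 (1999).

\bibitem[KL22]{KL22} V. Kazakov and F. Levkovich-Maslyuk, {\em Disc partition function of 2d $R^2$ gravity from DWG matrix model}, J. High Energy Phys. {\bf 01}, 190 (2022).

\bibitem[KP86]{KP86} R. Koteck\'y and D. Preiss, {\em Cluster expansion for abstract polymer models}, Commun. Math. Phys. {\bf 103}, 491-498 (1986).

\bibitem[KSW96a]{KSW96a} V. A. Kazakov, M. Staudacher, and T. Wynter, {\em Character expansion methods for matrix models of dually weighted graphs}, Commun. Math. Phys. {\bf 177}, 451-468 (1996).

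\bibitem[KSW96b]{KSW96b} V. A. Kazakov, M. Staudacher, and T. Wynter, {\em Exact solution of discrete two-dimensional $R^2$ gravity}, Nucl. Phys. B {\bf 471}, 309-333 (1996).

\bibitem[LZ04]{LZ04} S. Lando and A. Zvonkin, {\em Graphs on Surfaces and Their Applications}, Springer, 2004.

\bibitem[OP06]{OP06} A. Okounkov and R. Pandharipande, {\em Gromov--Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. {\bf 163}, 517-560 (2006).

\bibitem[Ro10]{Ro10} P. Rossi, {\em Gromov--Witten theory of orbicurves, the space of tri-polynomials and symplectic field theory of Seifert fibrations}, Math. Ann. {\bf 348}, 265-287 (2010).

\bibitem[Th98]{Th98} W. P. Thurston, {\em Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. {\bf 1}, 511-549 (1998).

\bibitem[Tu63]{Tu63} W. T. Tutte, {\em A census of planar maps}, Canad. J. Math. {\bf 15}, 249-271 (1963).

\end{thebibliography}
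\end{document}
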